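# Keisler's order detects the characteristic of a pseudofinite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that the theory of a pseudofinite field, or a completion of ACFA, is equivalent to the random graph in Keisler's order if and only if it has characteristic 0. Such theories of different positive characteristics are incomparable, as are the theories of symplectic spaces over different prime fields. Every group interpretable in a theory of the minimum unstable class satisfies the Baldwin–Saxl chain condition.

## 1. Introduction

A regular ultrafilter $U$ on $\lambda$ *saturates* a complete countable theory $T$ if $M^\lambda/U$ is $\lambda^+$-saturated for some, equivalently every, $M\models T$. Keisler [Kei] set $T\trianglelefteq T'$ if every regular ultrafilter saturating $T'$ saturates $T$.

**Previous results.** The stable theories form the two lowest classes [She]. The theory $T_{rg}$ of the random graph is minimum among the unstable theories [M1, Lemma 5.3]. Identifying its class is a basic open problem [MS4, Problem 13.8].

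The following theories are known to lie strictly above $T_{rg}$:

- all nonlow theories [MS1], with lowness itself a dividing line by Ulrich [U1];
- the generic clique-free hypergraphs [MS2, U2];
- specially constructed simple theories, which give incomparable classes and continuum many classes [MS3, MS4, MS5].

These results do not locate the main algebraic examples of simple unstable theories: pseudofinite fields, and ACFA, the theory of existentially closed difference fields. Both are unstable [Dur], so they lie at or above $T_{rg}$. Whether they are equivalent to it is the natural test case for the problem above. (I recall this question from Malliaris's survey [M2].) To my knowledge it had not been decided for any completion of either theory.

**New results.** For $p$ zero or prime, let $\mathcal F_p$ consist of the complete theories of pseudofinite fields of characteristic $p$ and the completions of ACFA of characteristic $p$. For $p$ prime, let $\mathrm{Sp}_p$ be the theory of an infinite-dimensional $\mathbb F_p$-space with a nondegenerate alternating form.

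**Theorem A.** A theory in $\mathcal F_p$ is Keisler-equivalent to $T_{rg}$ if and only if $p=0$.

**Theorem B.** For every prime $q$ and uncountable $\lambda$ there is a regular ultrafilter on $\lambda$ which saturates $T\in\mathcal F_p$ if and only if $p\ne q$, and saturates $\mathrm{Sp}_p$ if and only if $p\neq q$.

Thus theories in $\mathcal F_p$ and $\mathcal F_q$ are incomparable for distinct primes $p,q$, and the $\aleph_0$-categorical theories $\mathrm{Sp}_p$ form an infinite antichain.

**Theorem C.** If $T\trianglelefteq T_{rg}$, then every group interpretable in a model of $T$ satisfies the Baldwin–Saxl condition: for each uniformly definable family of subgroups there is $n$ such that any finite intersection of members equals the intersection of at most $n$ of them.

We do not characterize the whole class of $T_{rg}$, or decide whether all members of $\mathcal F_p$ are equivalent when $p>0$.

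**Method.** We follow the scheme of [U1], which rests on the separation of variables of [MS1]. One builds an ultrafilter on a Boolean algebra with small antichains and solves saturation problems on fresh coordinates, using a uniform finite bound to stay within ZFC. The chain condition then omits a type.

In [U1] the bound is lowness. Here it is a bound on the degree and genus of covers of the line. The chain condition of [U1] does not by itself separate our theories, so we also keep the ultrafilter outside a Ramsey-theoretic ideal. This use of Ramsey theory is inspired by Malliaris and Shelah's shearing [MS6].

## 2. Preliminaries

Unless stated otherwise, $U$ is a regular ultrafilter on $\lambda$. We write $X^*=X^\lambda/U$, and $a(t)$ for a representative of $a\in X^*$. *Small* means of size at most $\lambda$. By regularity, a small set $A$ has finite subsets $A_t$ such that each $a\in A$ lies in almost all $A_t$. If $T$ is interpretable in $T'$, then $T\trianglelefteq T'$.

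We use these published facts.

**(F1)** ACFA is model complete, and every field with an automorphism embeds in a model. If $L$ is an algebraically closed field with an automorphism, then $\mathrm{ACFA}\cup\mathrm{Diag}(L)$ is complete. Up to elementary equivalence, the fixed fields of models of ACFA are exactly the pseudofinite fields [CH, Afs].

**(F2)** (Riemann existence [SGA1, XIII.2.12].) Let $\Omega$ be algebraically closed of characteristic 0 and $S\subset\Omega$ finite. Let $G_S$ be the Galois group of the maximal extension of $\Omega(x)$ unramified outside $S\cup\{\infty\}$. Then $G_S$ is topologically generated by elements $g_a$ ($a\in S$), with $g_a$ in an inertia group over $a$.

**(F3)** Fix a prime $q$, integers $d\le e$, and a number of colours. For $n$ large, every colouring of the $d$-dimensional subspaces of $\mathbb F_q^n$ is constant within some $e$-dimensional subspace [GLR]. For $n$ large, every colouring of the vectors of $\mathbb F_q^n$ is constant on an affine line [HJ].

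**(F4)** If $B$ is a complete ccc Boolean algebra with $|B|\le 2^\lambda$, there is a surjective homomorphism $j:\mathcal P(\lambda)\to B$ such that $j^{-1}(1)$ is a regular $\lambda^+$-good filter [MS1, Theorems 5.2 and 8.1].

For $\Omega$ algebraically closed and $x$ transcendental, put
$$\widetilde\Omega=\Omega(x)^{alg},\qquad G(\Omega)=\operatorname{Aut}(\widetilde\Omega/\Omega(x)).$$
If $k$ is an algebraically closed subfield of an ultraproduct of fields $\Omega_t$, we take $\widetilde k$ inside the ultraproduct of the $\widetilde\Omega_t$.

**Lemma 2.1.** Let the $\Omega_t$ be algebraically closed of the same characteristic, with any ultrafilter. Let $N=k(x,z)$ be finite Galois over $k(x)$. For almost all $t$, the extension $N_t=\Omega_t(x,z(t))$ is Galois with the same group, its automorphisms being given by the corresponding rational expressions. If $N$ is unramified outside $S\cup\{\infty\}$, with $S\subset k$ finite, then almost every $N_t$ is unramified outside $S(t)\cup\{\infty\}$.

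In particular, $G(k)$-conjugate finite tuples have conjugate representatives for almost all $t$.

*Proof.* Irreducibility of a bivariate polynomial of given degree is first order, and $k$ is an elementary subfield of the ultraproduct. So the equation of $z$ stays irreducible. The rest is witnessed by finitely many polynomial identities, which transfer by Łoś's theorem. For ramification, use the multiplication table and discriminant of a basis of the integral closure of $k[x]$ in $N$. For the last assertion in characteristic $p>0$, first raise the entries to a $p$-power that makes them separable. ∎

Call a tuple in $\widetilde\Omega$ *$m$-bounded* if it has length at most $m$ and each entry is a root of a polynomial in $\Omega[x,Y]$, monic in $Y$, of total degree at most $m$.

**Lemma 2.2.** For each characteristic and each $m$ there is $e$, independent of $\Omega$, with the following property. Two $m$-bounded tuples of equal length are $G(\Omega)$-conjugate if and only if they satisfy the same polynomials in $\Omega[x,\bar Y]$ of degree at most $e$.

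*Proof.* Otherwise take a nonprincipal ultraproduct of counterexamples, one for each $e$, and let $k$ be the ultraproduct of the constant fields. The resulting tuples are algebraic over $k(x)$ and satisfy the same polynomials, so they are conjugate. This contradicts Lemma 2.1. ∎

## 3. Lifting automorphisms implies saturation

Say that $U$ has property **$(L_p)$** if, for every algebraically closed $\Omega$ of characteristic $p$ and every small algebraically closed $k\subseteq\Omega^*$, the restriction map $G(\Omega)^*\to G(k)$ is onto.

**Proposition 3.1.** If $U$ has $(L_p)$, then $U$ saturates every theory in $\mathcal F_p$.

*Proof.* By (F1) it suffices to treat a model $(M,\sigma)$ of ACFA. Let $k\prec M^*$ be small. Take $x_1,x_2,\dots$ algebraically independent over $M$, and put
$$M_n=M(x_1,\dots,x_n)^{alg},\qquad L_n=k(x_1,\dots,x_n)^{alg}\subseteq M_n^*.$$
Let $M_\infty$ and $L$ be the respective unions.

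*Claim.* Every field automorphism $\tau$ of $L$ over $k$ is induced by an element of $\operatorname{Aut}(M_\infty/M)^*$.

First, for each $n$, the elements $(\tau x_1)(t),\dots,(\tau x_n)(t)$ are almost always algebraically independent over $M$. Indeed, extend $\tau x_1,\dots,\tau x_n$ to a transcendence basis $y_1,\dots,y_r$ of some $L_r$ over $k$. By Łoś's theorem, $x_1,\dots,x_r$ are almost always algebraic over $M(y_1(t),\dots,y_r(t))$.

We now choose $g_n\in\operatorname{Aut}(M_\infty/M_{n-1})^*$ so that $g_1\cdots g_n$ agrees with $\tau$ on $L_n$. Given $g_1,\dots,g_n$, let $\rho=(g_1\cdots g_n)^{-1}\tau$. It fixes $L_n$. By the previous paragraph, $(\rho x_{n+1})(t)\notin M_n$ almost always. So some $h\in\operatorname{Aut}(M_\infty/M_n)^*$ sends $x_{n+1}$ to $\rho x_{n+1}$.

Then $h^{-1}\rho$ restricts to an automorphism of $L_{n+1}$ over $L_n(x_{n+1})$. Lift it by $(L_p)$, applied to $L_n\subseteq M_n^*$, and extend each coordinate to $M_\infty$. Call the result $h'$ and put $g_{n+1}=hh'$.

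Finally choose integers $n(t)$ tending to infinity along $U$, and set $g(t)=g_1(t)\cdots g_{n(t)}(t)$. For each $n$, the element $g$ agrees with $g_1\cdots g_n$ on $M_n^*$. This proves the Claim.

Let $\pi$ be a complete 1-type over $k$, realized by $b$ in an elementary extension. The algebraically closed difference field generated by $b$ has countable transcendence degree over $k$. After adjoining countably many further transcendentals, we may regard it as a difference subfield of $(L,\sigma')$, for an automorphism $\sigma'$ extending $\sigma^*|_k$.

Extend $\sigma$ to an automorphism $\sigma_0$ of $M_\infty$ fixing every $x_i$. Then $\sigma_0^*$ preserves $L$. Applying the Claim to $(\sigma_0^*)^{-1}\sigma'$ gives automorphisms $\sigma_t$ of $M_\infty$, extending $\sigma$, whose ultraproduct restricts to $\sigma'$.

Embed $(M_\infty,\sigma_t)$ in a model $N_t$ of ACFA. By (F1), $M\prec N_t$, and $b$ realizes $\pi$ in $\prod N_t/U$. Choose finite sets $\pi_t\subseteq\pi$ by regularity. Choose $b'(t)\in M$ satisfying those formulas of $\pi_t$, with parameters evaluated at $t$, that $b(t)$ satisfies in $N_t$. Then $b'\in M^*$ realizes $\pi$. ∎

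## 4. Characteristic zero

**Lemma 4.1.** Suppose $U$ saturates $T_{rg}$. Let $X$ be a set, $A\subseteq X^*$ small, $C$ a nonempty metrizable profinite space, and $f:A\to C$. There are maps $f_t:X\to C$ with $\lim_U f_t(a(t))=f(a)$ for all $a\in A$.

*Proof.* For $C=\{0,1\}$, embed $X$ in a random graph and realize the type of a vertex adjacent to $f^{-1}(1)$ and nonadjacent to $f^{-1}(0)$. For $C=2^{\mathbb N}$, do this in each coordinate. A general $C$ is a retract of $2^{\mathbb N}$. ∎

**Proposition 4.2.** If $U$ saturates $T_{rg}$, then $U$ has $(L_0)$.

*Proof.* Fix $\Omega$, $k$ and $\tau\in G(k)$. By (F2) and compactness of $G(\Omega)^\Omega$, there is a family $(g_a)_{a\in\Omega}$ in $G(\Omega)$ such that, for every finite $S\subset\Omega$:

- the $g_a$ with $a\in S$ topologically generate $G_S$;
- every other $g_a$ is trivial in $G_S$.

This is the compactness step in Douady's description of $G(\mathbb C)$.

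For $a\in k$, let $h_a\in G(k)$ be the restriction of $(g_{a(t)})_t$. By Lemma 2.1, the family $(h_a)_{a\in k}$ has the same two properties over $k$.

Let $\widehat F(S)$ be the free profinite group on a finite set $S$. For $S'\subseteq S$, write $w\mapsto w|S'$ for the homomorphism deleting the other letters. By compactness there are words $w_S\in\widehat F(S)$, for finite $S\subset k$, which are compatible under deletion and such that $w_S((h_a)_{a\in S})$ equals $\tau$ on all extensions unramified outside $S\cup\{\infty\}$.

By regularity choose finite $Y_t\subset\Omega$ such that each $a\in k$ has $a(t)\in Y_t$ almost always. We shall find $u_t\in\widehat F(Y_t)$ with
$$\lim_U\,u_t|S(t)=w_S\quad\text{for every finite }S\subset k.\tag{1}$$
Here $S(t)$ is identified with $S$, which is possible for almost all $t$.

Order $\Omega$ linearly, so that each $n$-element subset of $\Omega$ or $\Omega^*$ is identified with $\{1,\dots,n\}$. Let $\mathrm{Br}_n\le\widehat F(\{1,\dots,n\})$ be the closed subgroup of *Brunnian* words: those killed by deleting any one letter.

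We define $u_{t,n}$ satisfying (1) for $|S|\le n$, starting with $u_{t,0}=1$. Given $u_{t,n-1}$, put $v_S=\lim_U u_{t,n-1}|S(t)$. If $|S|=n$, then $v_S^{-1}w_S\in\mathrm{Br}_n$ by the induction hypothesis. Lemma 4.1 gives maps $f_t:[\Omega]^n\to\mathrm{Br}_n$ with $\lim_U f_t(S(t))=v_S^{-1}w_S$ for all $S\in[k]^n$. Reading $f_t(Z)$ as a word in the letters $Z$, set
$$u_{t,n}=u_{t,n-1}\prod_{Z\in[Y_t]^n}f_t(Z),$$
with the factors in any order. Restriction to $S(t)$ kills every factor with $Z\not\subseteq S(t)$. So (1) now holds for $|S|\le n$.

Put $u_t=u_{t,|Y_t|}$. Stages after the $n$th do not change restrictions to sets of size at most $n$, so (1) holds.

Let $\sigma_t\in G(\Omega)$ be $u_t$ evaluated at $(g_a)_{a\in Y_t}$. Let $N/k(x)$ be finite Galois and unramified outside $S\cup\{\infty\}$. For almost all $t$, the action of $\sigma_t$ on $N_t$ is that of $u_t|S(t)$. By (1) and Lemma 2.1, this action almost always corresponds to $\tau|_N$. Hence $(\sigma_t)_t$ restricts to $\tau$. ∎

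## 5. A Ramsey lemma for covers of the line

Fix a prime $q$. A nonzero vector of $\bigoplus_{\mathbb N}\mathbb F_q$ is *normalized* if its first nonzero coordinate is 1. The position of that coordinate is its *lead*. Let $P$ be the set of normalized vectors. A *$d$-block* is the set of normalized vectors in a $d$-dimensional subspace.

Let $G=G(\Omega)$, where $\operatorname{char}\Omega\ne q$. The *complexity* of an open subgroup, or of a left coset of it, is the maximum of the degree and genus of the corresponding separable extension of $\Omega(x)$. We use two standard consequences of Riemann–Hurwitz, Castelnuovo's inequality and Kummer theory (see [Sti]). Each bound in a conclusion depends only on $q$ and the bounds in its hypothesis.

**(C1)** Bounded complexity is preserved by passing to overgroups, conjugates, and intersections of boundedly many subgroups. Stabilizers of $m$-bounded tuples have bounded complexity.

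**(C2)** Let $K$ have bounded complexity. A character $K\to\mathbb F_q$ whose kernel has bounded complexity ramifies at boundedly many places of the field of $K$. Only boundedly many characters are unramified outside a given set of places of bounded size.

The last assertion is where $\operatorname{char}\Omega\neq q$ is needed: for genus $g$ and $r$ places there are at most $q^{2g+r}$ such characters.

**Lemma 5.1.** Given $m$ and $d$, every block $C$ of sufficiently large dimension has the following property. If $(X_v)_{v\in C}$ are cosets of complexity at most $m$, then $\bigcap_{v\in C'}X_v\ne\emptyset$ for some $d$-block $C'\subseteq C$.

*Proof.* Assume $d\ge2$. "Bounded" means bounded in terms of $m,d,q$.

Let $H=\operatorname{Sym}(m)$. For each $v$, let $A_v:G\to H$ be the action on the translates of $X_v$, and choose $h_v\in A_v(X_v)$. Then $\ker A_v$ has bounded complexity and $A_v^{-1}(h_v)\subseteq X_v$. For $N\le H$ write $X_v(N)=A_v^{-1}(h_vN)$, a coset of $A_v^{-1}(N)$.

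*Step 1: homogeneity.* Let $\Pi$ be the set of normalized vectors of $\mathbb F_q^d$. The reduced echelon basis of a $d$-dimensional subspace $W$ gives an isomorphism $\iota_W:\mathbb F_q^d\to W$. Put $D=d|H|$, and let $n$ be large. By (F3), pass to a subspace of dimension $D+n$ in which the following hold.

(a) The image $\Gamma\le H^\Pi$ of $G$ under $(A_{\iota_Ww})_{w\in\Pi}$ is independent of $W$.

(b) For each $N\le H$, the statement "$X_v(N)$ is the same for the $q$ normalized vectors of least lead" has the same truth value in all 2-dimensional subspaces.

Identify this subspace with $\mathbb F_q^D\times\mathbb F_q^n$ by its reduced echelon basis. This respects normalization, comparison of leads, and reduced echelon bases.

Two distinct normalized vectors with equal lead have the least lead in their span. So if the statement in (b) holds in one plane, then $X_v(N)$ depends only on the lead of $v$.

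*Step 2: reduction.* Choose $N\le H$ minimal such that $X_v(N)$ depends only on the lead of $v$. This is possible because $H$ qualifies. The cosets attached to the leads $1,\dots,D$ each have Haar measure at least $1/|H|$. So some $g\in G$ lies in $d$ of them, say those with leads $i_1<\dots<i_d$.

For $w\in\Pi$ and $u\in\mathbb F_q^n$, put $[w,u]=(\sum_j w_je_{i_j},\,u)$. For each linear map $\phi:\mathbb F_q^d\to\mathbb F_q^n$, the map $w\mapsto[w,\phi w]$ is of the form $\iota_W$. The subgroup
$$K=\bigcap_{w\in\Pi}A_{[w,\phi w]}^{-1}(N)$$
is independent of $\phi$ and has bounded complexity. For every $\phi$, its image under $(A_{[w,\phi w]})_w$ is $\Delta=\Gamma\cap N^\Pi$.

It suffices to prove $\Delta=N^\Pi$. In that case some $g'\in K$ satisfies $A_v(gg')=h_v$ for all $v=[w,0]$, as required.

Suppose $\Delta\ne N^\Pi$. We shall deduce:

$(*)$ There are $w_0\in\Pi$, a proper subgroup $N'<N$, and a bounded collection of subgroups of bounded index in $G$, such that every $A_{[w_0,u]}^{-1}(N')$ contains one of them.

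This gives a contradiction. A subgroup of bounded index has boundedly many overgroups, each with boundedly many cosets. So $u\mapsto X_{[w_0,u]}(N')$ takes boundedly many values. For $n$ large it is constant on an affine line, by (F3). Thus the statement in (b) holds for $N'$ in one plane, contrary to the minimality of $N$.

*Step 3: proof of $(*)$.* Choose $\Pi'\subseteq\Pi$ minimal such that the projection $\Delta'$ of $\Delta$ to $N^{\Pi'}$ is proper.

If $\Pi'=\{w_0\}$, take $N'=\Delta'$. Every $A_{[w_0,u]}^{-1}(N')$ contains $K$.

If $\Pi'=\{w_0,w_1\}$, take $N'=\{a:(a,1)\in\Delta'\}$. This is proper because $\Delta'$ is proper and projects onto the second factor. For any $u$, choose $\phi$ with $\phi w_0=u$ and $\phi w_1=0$. It follows that $A_{[w_0,u]}^{-1}(N')$ contains $K\cap\ker A_{[w_1,0]}$.

Now let $|\Pi'|\ge3$. We use the commutator argument from Ribet's lemma. Given distinct $w,w',w''\in\Pi'$ and $a,b\in N$, minimality gives elements of $\Delta'$ supported on $\{w,w'\}$ and on $\{w,w''\}$, with $w$-coordinates $a$ and $b$ respectively. Their commutator is supported on $w$. Hence $\Delta'\supseteq[N,N]^{\Pi'}$.

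There are therefore a prime $\ell$ dividing $|N|$ and characters $\chi_w:N\to\mathbb F_\ell$ ($w\in\Pi$), with some $\chi_{w_0}\neq0$, whose sum vanishes on $\Delta$. Put $\chi_{w,u}=\chi_w\circ A_{[w,u]}|_K$. Then
$$\sum_{w\in\Pi}\chi_{w,\phi w}=0\quad\text{for every linear }\phi.\tag{2}$$
It suffices to show that $\chi_{w_0,u}$ takes boundedly many values as $u$ varies, since then $(*)$ holds with $N'=\ker\chi_{w_0}$.

As $\phi$ ranges over the maps with $\phi w_0=u$, each $\phi w$ with $w\ne w_0$ is uniformly distributed.

*Case $\ell\ne q$.* Summing (2) over these $\phi$ gives
$$q^{n(d-1)}\chi_{w_0,u}=-q^{n(d-2)}\sum_{w\ne w_0}\sum_{u'}\chi_{w,u'}.$$
Since $q$ is invertible in $\mathbb F_\ell$, the character $\chi_{w_0,u}$ is independent of $u$.

*Case $\ell=q$.* By (C1) and (C2), each $\chi_{w,u}$ ramifies at no more than $b$ places, with $b$ bounded. Call a place *popular* if, for some $w$, it ramifies in $\chi_{w,u}$ for at least a fraction $1/|\Pi|$ of all $u$. There are at most $b|\Pi|^2$ popular places.

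Suppose a place ramifies in $\chi_{w_0,u}$. By (2), for every $\phi$ with $\phi w_0=u$ it also ramifies in some $\chi_{w,\phi w}$ with $w\ne w_0$. By uniform distribution it is popular. So every $\chi_{w_0,u}$ is unramified outside the popular places, and (C2) finishes the proof. ∎

**Corollary 5.2.** Given $m,d,r$, there is $n$ with the following property. If cosets of complexity at most $m$ are indexed by a product of $r$ many $n$-blocks, then those indexed by some product of $d$-subblocks have a common point.

*Proof.* Induct on $r$. Let $m'$ bound the complexity of a nonempty intersection of $q^d$ cosets of complexity at most $m$. Shrink the first $r-1$ blocks to a fixed dimension adequate for $(m',d,r-1)$. Apply Lemma 5.1 to the last block repeatedly, once for each tuple from the other blocks, ending with a $d$-block. Each fibre now has nonempty intersection, which is a coset of complexity at most $m'$. Apply the induction hypothesis to these intersections. ∎

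## 6. The ultrafilter

Fix a prime $q$ and an uncountable $\lambda$. For each characteristic $p\ne q$, including 0, fix an algebraically closed field $\Omega_p$ of size $\lambda$.

Let $\mathbb P$ be the finite-support product with the following coordinates:

- for each $\gamma<\omega_1$, a coordinate choosing an element $\dot v_\gamma\in P$;
- one coordinate choosing an integer $\dot n$;
- for each $\xi<2^\lambda$ and $p\ne q$, a coordinate $(\xi,p)$ whose conditions are the nonempty clopen subsets of $G(\Omega_p)$, ordered by inclusion.

Conditions are cylinders of positive measure in a product probability space, and incompatible conditions are disjoint. So $\mathbb P$ is ccc, and its completion $B$ has size $2^\lambda$.

Let $\mathbb P_\xi$ omit the coordinates $(\eta,p)$ with $\eta\ge\xi$, and let $B_\xi\subseteq B$ be its completion. Since $\operatorname{cf}(2^\lambda)>\lambda$, every small subset of $B$ lies in some $B_\xi$.

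Call $b\in B$ **large** if, for every finite $s\subset\omega_1$ and every $d$, there are $d$-blocks $(C_\gamma)_{\gamma\in s}$ and a condition $r$ not mentioning $s$ such that
$$r\cup f\le b\quad\text{for all }f\in\prod_{\gamma\in s}C_\gamma.$$
If $b\in B_\xi$, we can take $r\in\mathbb P_\xi$. The product of blocks is finite, so we can strengthen $r$, without mentioning $s$, until every $r\cup f$ lies in any prescribed dense open set.

**Lemma 6.1.** The elements that are not large form a proper ideal.

*Proof.* Clearly 1 is large and largeness is upward closed. Suppose $b_0\vee b_1$ is large, and fix $(s,d)$. Take a witness with much larger blocks, and strengthen $r$ so that each $r\cup f$ lies below $b_0$ or below $b_1$. Applying (F3) one coordinate at a time gives an $(s,d)$-witness for one of them.

A witness for $(s,d)$ yields witnesses for all smaller pairs. So one of $b_0,b_1$ has witnesses for all pairs. ∎

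Let $P_n=P\cap\mathbb F_q^n$. For finite $s\subset\omega_1$, put
$$e_s=[\![\,(\dot v_\gamma)_{\gamma\in s}\text{ is linearly independent and lies in }P_{\dot n}\,]\!]\in B_0.$$
These elements form a filter base. Each is large: choose blocks in independent subspaces, and then make $\dot n$ large enough.

Below, a *name* for a ground-model object is a countable maximal antichain labelled by such objects. A *problem* consists of a characteristic $p\neq q$ and names $(\dot X_\alpha)_{\alpha<\lambda}$, where every value of $\dot X_\alpha$ is either empty or a coset in $G(\Omega_p)$ of complexity at most some fixed $m_\alpha\in\mathbb N$. For finite $u\subset\lambda$, put
$$a_u=[\![\,\textstyle\bigcap_{\alpha\in u}\dot X_\alpha\ne\emptyset\,]\!].$$
A *solution* is a family $(b_\alpha)_{\alpha<\lambda}$ with $\bigwedge_{\alpha\in u}b_\alpha\le a_u$ for all finite $u$.

**Proposition 6.2.** There is an ultrafilter $\mathcal V$ on $B$ which consists of large elements, contains every $e_s$, and contains a solution of each problem whose elements $a_u$ all lie in $\mathcal V$.

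*Proof.* There are $2^\lambda$ problems. List them in order type $2^\lambda$, each cofinally often. We build increasing ultrafilters $\mathcal V_\xi$ on $B_\xi$ consisting of large elements.

By Lemma 6.1, any filter of large elements in a subalgebra extends to an ultrafilter of large elements there. This handles stage 0, starting from the $e_s$, and the limit stages.

Suppose the $\xi$th problem consists of $B_\xi$-names and all its $a_u$ lie in $\mathcal V_\xi$. (Otherwise just extend $\mathcal V_\xi$.) Put
$$b_\alpha=\bigvee\{\,r\cup\{(\xi,p)\mapsto X\}: r\in\mathbb P_\xi,\ r\Vdash\dot X_\alpha=X\ne\emptyset\,\}.$$
This is a solution, because compatible conditions have intersecting $(\xi,p)$-coordinates. It remains to show that $c\wedge\bigwedge_{\alpha\in u}b_\alpha$ is large for $c\in\mathcal V_\xi$ and finite $u$.

Fix $(s,d)$. By (C1), there is a bound $m$ on the complexity of all nonempty values of $\bigcap_{\alpha\in u}\dot X_\alpha$. Take $n$ from Corollary 5.2 for $(m,d,|s|)$. Since $c\wedge a_u$ is large, it has an $(s,n)$-witness with $r\in\mathbb P_\xi$.

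Strengthen $r$ so that each $r\cup f$ decides $\dot X_\alpha$ for all $\alpha\in u$. Let $X_f\neq\emptyset$ be the intersection of the decided values. By Corollary 5.2, shrink to $d$-blocks on which the clopen set $X=\bigcap_fX_f$ is nonempty. Then $r\cup\{(\xi,p)\mapsto X\}$ is the required witness.

Thus we can choose $\mathcal V_{\xi+1}$ to contain all $b_\alpha$. Finally put $\mathcal V=\bigcup_\xi\mathcal V_\xi$. ∎

Take $j:\mathcal P(\lambda)\to B$ from (F4), and put $\mathcal D=j^{-1}(1)$. Then $U_q=j^{-1}(\mathcal V)$ is a regular ultrafilter.

**Proposition 6.3.** $U_q$ has $(L_p)$ for every $p\ne q$.

*Proof.* Fix $\Omega$, $k$ and $\tau\in G(k)$. List the elements of $\widetilde k$ integral over $k[x]$ as $(y_\alpha)_{\alpha<\lambda}$, and put $z_\alpha=\tau y_\alpha$. Choose a monic polynomial over $k[x]$ with roots $y_\alpha$ and $z_\alpha$. Choose representatives of its coefficients and of $y_\alpha,z_\alpha$ so that both are roots at every $t$.

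For finite $u\subset\lambda$, let $A_u$ be the set of $t$ at which $(y_\alpha(t))_{\alpha\in u}$ and $(z_\alpha(t))_{\alpha\in u}$ are conjugate. By Lemma 2.1, $A_u\in U_q$. By Lemma 2.2, $A_u$ is defined by a formula $\theta_u$ of the structure $(\widetilde\Omega,\Omega,x)$. This formula says that two finite lists of monomials have the same linear relations over the constant field.

We convert this into a problem. Give each formula with the chosen representatives as parameters the Boolean value $j(\{t:\text{it holds at }t\})$. In a $B$-generic extension, the formulas whose values lie in the generic filter are finitely satisfiable. So they have a model, a pair of algebraically closed fields $K\subset K'$ with $x\notin K$.

In this model the chosen coefficients lie in an algebraically closed $k_1\subseteq K$ of size at most $\lambda$, and all $y_\alpha,z_\alpha$ lie in $\widetilde k_1$. Embed $\widetilde k_1$ in $\widetilde\Omega_p$, fixing $x$ and sending $k_1$ into $\Omega_p$. The field $\widetilde k_1$ is linearly disjoint over $k_1$ from either constant field, so this preserves the truth value of each $\theta_u$.

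We obtain names $\dot y_\alpha,\dot z_\alpha$ for elements of $\widetilde\Omega_p$, satisfying the original degree bounds, with $[\![\theta_u]\!]=j(A_u)$. Put
$$\dot X_\alpha=\{g\in G(\Omega_p):g\dot y_\alpha=\dot z_\alpha\},$$
computed in the ground model for each pair of values. By (C1) this is a problem. By Lemma 2.2, $a_u=j(A_u)\in\mathcal V$.

Take a solution $(b_\alpha)$ in $\mathcal V$, and sets $Y_\alpha$ with $j(Y_\alpha)=b_\alpha$. The sets
$$E_u=\Bigl\{t:\text{for all }u'\subseteq u,\ t\in\bigcap_{\alpha\in u'}Y_\alpha\text{ implies }t\in A_{u'}\Bigr\}$$
lie in $\mathcal D$ and decrease as $u$ grows. By goodness and regularity there is a point-finite family $(E'_\alpha)$ in $\mathcal D$ with $\bigcap_{\alpha\in u}E'_\alpha\subseteq E_u$.

Let $u(t)=\{\alpha:t\in Y_\alpha\cap E'_\alpha\}$. Then $t\in A_{u(t)}$, so some $\sigma_t\in G(\Omega)$ sends $y_\alpha(t)$ to $z_\alpha(t)$ for all $\alpha\in u(t)$. Each $\alpha$ lies in almost all $u(t)$, and the $y_\alpha$ generate $\widetilde k$. So $(\sigma_t)_t$ restricts to $\tau$. ∎

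Say that $T$ has a **$q$-linear pattern** if there are a formula $\varphi(\bar x,\bar y)$, an integer $d$, and tuples $(c_v)_{v\in P}$ in a model $M$ such that $\{\varphi(\bar x,c_v):v\in S\}$ is consistent for every finite linearly independent $S$, and inconsistent for every $d$-block $S$.

**Proposition 6.4.** $U_q$ saturates no theory with a $q$-linear pattern.

*Proof.* Lift the countable antichain deciding $\dot v_\gamma$ to a partition of $\lambda$. This gives $f_\gamma:\lambda\to P$ with $j(f_\gamma^{-1}(v))=[\![\dot v_\gamma=v]\!]$. For finite $s$ and any $R\subseteq P^s$,
$$j\{t:(f_\gamma(t))_{\gamma\in s}\in R\}=[\![(\dot v_\gamma)_{\gamma\in s}\in R]\!],\tag{3}$$
because the two sides agree on each member of the maximal antichain deciding these coordinates.

Let $c^\gamma\in M^*$ be represented by $t\mapsto c_{f_\gamma(t)}$. Since all $e_s\in\mathcal V$, the type $\{\varphi(\bar x,c^\gamma):\gamma<\omega_1\}$ is finitely satisfiable. Suppose $\bar a$ realizes it, and put
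$$b_\gamma=j\{t:M\models\varphi(\bar a(t),c_{f_\gamma(t)})\}\in\mathcal V.$$
Let $\dot F$ name the finite set
$$P_{\dot n}\cap\{\dot v_\gamma:b_\gamma\text{ lies in the generic filter}\}.$$
By (3), it is forced that $\{\varphi(\bar x,c_v):v\in\dot F\}$ is consistent. So $\dot F$ contains no $d$-block.

By ccc, a countable maximal antichain of conditions decides $\dot F$. Choose $\gamma<\omega_1$ mentioned by none of them. The element $[\![\dot v_\gamma\in\dot F]\!]$ lies above $b_\gamma\wedge e_{\{\gamma\}}$, so it is large. Thus there are a $d$-block $C$ and a condition $r$ not mentioning $\gamma$ such that
$$r\cup\{\gamma\mapsto v\}\Vdash v\in\dot F\quad\text{for all }v\in C.$$
Strengthen $r$, still not mentioning $\gamma$, to decide $\dot F=F$. Then $C\subseteq F$, a contradiction. ∎

## 7. Proofs of the theorems

**Lemma 7.1.** If $p$ is prime and $T\in\mathcal F_p$, then $\mathrm{Sp}_p\trianglelefteq T$.

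*Proof.* By (F1), assume $T=\operatorname{Th}(F)$ with $F$ pseudofinite. The image of $y\mapsto y^p-y$ has index $p$ in $F$. Let $\operatorname{tr}:F\to\mathbb F_p$ be the quotient map, which is definable with a parameter.

If $a_1,\dots,a_n$ are $\mathbb F_p$-independent, the curve $y_i^p-y_i=a_ix-c_i$ ($i\le n$) is absolutely irreducible for any $c_i$. This follows from Artin–Schreier theory, since no polynomial of degree one has the form $h^p-h$ in $F^{alg}(x)$. As $F$ is pseudo-algebraically closed [Ax], the values $\operatorname{tr}(a_ix)$ can be prescribed arbitrarily. The same holds in $F^*$.

Let $(W,\beta)$ be the countable model of $\mathrm{Sp}_p$, and embed $W$ additively in $F$. By quantifier elimination, a nonalgebraic 1-type over a small subspace $A\subseteq W^*$ says that $x\notin A$ and $\beta(x,a)=f(a)$ for $a\in A$, where $f$ is linear.

If $U$ saturates $T$, there is $b\in F^*$ with $\operatorname{tr}(ba)=f(a)$ for all $a\in A$. On any finite subset of $W$, the functional $a\mapsto\operatorname{tr}(b(t)a)$ equals $\beta(w,\cdot)$ for infinitely many $w\in W$. Regularity now realizes the type. ∎

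**Proof of Theorem B.** By Propositions 6.3 and 3.1, $U_q$ saturates all members of $\mathcal F_p$ for $p\ne q$. By Lemma 7.1 it saturates $\mathrm{Sp}_p$ for primes $p\ne q$.

Embed $\bigoplus_{\mathbb N}\mathbb F_q$ in a model of $\mathrm{Sp}_q$. The formula $\beta(x,y)\ne0$, with $c_v=v$ and $d=2$, is a $q$-linear pattern. So $U_q$ does not saturate $\mathrm{Sp}_q$. By Lemma 7.1 it saturates no member of $\mathcal F_q$. ∎

**Proof of Theorem A.** Every $T\in\mathcal F_p$ is unstable, so $T_{rg}\trianglelefteq T$. If $p=0$, Propositions 4.2 and 3.1 give $T\trianglelefteq T_{rg}$. If $p$ is prime, then $U_p$ saturates the members of $\mathcal F_0$, and hence $T_{rg}$, but does not saturate $T$. ∎

**Proof of Theorem C.** By [U1], $T$ is low, and in particular simple. Suppose the Baldwin–Saxl condition fails for a family $\mathcal H$. By compactness, in some model there are $H_i\in\mathcal H$ and elements $g_i$ ($i\in\mathbb N$) with $g_i\in H_j$ exactly when $i\ne j$.

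In a simple theory there is $e$ such that chains of finite intersections from $\mathcal H$, each step intersecting with one more member and having index greater than $e$, have bounded length [Wag, Theorem 4.2.12]. So some finite intersection $K$ of the $H_i$ satisfies $[K:K\cap H_i]\le e$ for all $i$.

Let $\mathcal N$ consist of the normal cores in $K$ of the groups $K\cap H$, for $H\in\mathcal H$ with $[K:K\cap H]\le e$. This family is uniformly definable, and its members have index at most $e!$ in $K$.

The group $Q=K/\bigcap\mathcal N$ is infinite, because all but finitely many $g_i$ lie in $K$ and their images are distinct. It embeds in a product of finite groups of bounded order, so it is locally finite of finite exponent. Every infinite locally finite group has an infinite abelian subgroup [HK]. Hence $Q$ has an infinite elementary abelian $q$-subgroup $E$ for some prime $q$.

Write $E$ additively, and identify members of $\mathcal N$ with their images in $Q$. Choose inductively $0\neq a_i\in E\cap\bigcap_{j<i}N_j$ and $N_i\in\mathcal N$ with $a_i\notin N_i$. By Ramsey's theorem and the bound on indices, pass to a subsequence in which $a_i\equiv a_{i'}\pmod{N_j}$ whenever $i<i'<j$. Put $a'_i=a_{2i}-a_{2i+1}$ and $N'_i=N_{2i}$. Then $a'_i\in N'_j$ exactly when $i\ne j$.

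Given $n$, list the linear functionals on $\mathbb F_q^n$ as $f_1,\dots,f_r$. For $v\in P_n$, let $c_v\in K$ lift $\sum_if_i(v)a'_i$. Let $\varphi(\bar x,y)$ say that $\bar x$ defines a member of $\mathcal N$ not containing $y$.

If $S\subseteq P_n$ is linearly independent, some $f_i$ is nonzero throughout $S$, so $N'_i$ omits every $c_v$ with $v\in S$. If $q^d>e!$, then for each $N\in\mathcal N$ the homomorphism $v\mapsto\sum_i f_i(v)a'_i \bmod N$ has nonzero kernel on every $d$-dimensional subspace. So the instances of $\varphi$ along any $d$-block are inconsistent.

By compactness, $T$ has a $q$-linear pattern. Thus $U_q$ saturates $T_{rg}$ but not $T$, a contradiction. ∎
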